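\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,times}
\usepackage[colorlinks]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand\cE{\mathcal{E}}\newcommand\cL{\mathcal{L}}\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}\newcommand\cU{\mathcal{U}}\newcommand\cX{\mathcal{X}}
\newcommand\GG{\mathbb{G}}\newcommand\PP{\mathbb{P}}\newcommand\QQ{\mathbb{Q}}
\newcommand\HH{\mathrm{H}}
\newcommand\Mg[1]{\overline{\mathcal{M}}_{#1}}
\newcommand\M{\overline{M}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\len{len}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Res{Res}

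\begin{document}

\title[Gorenstein degenerations and the log MMP for $\M_g$]{Gorenstein degenerations and the failure of\\ the modularity principle for $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every sufficiently large genus the modularity principle for the log minimal model program for $\M_g$ fails on the whole interval $0\le\alpha\le 3/8$. The model $\M_g(\alpha)$, with its natural polarization, is not the good moduli space of any open substack of the stack of canonically polarized Gorenstein curves, reduced or not. This includes the canonical model. The proof bounds the characters of an arbitrary Gorenstein degeneration by means of residues and syzygies, and compares them with the intersection numbers of a pencil of three-pointed plane quartics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

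The Hassett--Keel program approaches the canonical model of $\M_g$ through the varieties
\[
\M_g(\alpha)=\Proj\bigoplus_{m\ge0}\HH^0\bigl(\Mg g,\lfloor m(K+\alpha\delta)\rfloor\bigr),\qquad \alpha\in[0,1]\cap\QQ .
\]
Let $\cU_g$ be the stack of complete connected Gorenstein curves of genus $g$ with ample dualizing sheaf. The \emph{modularity principle} of Alper, Fedorchuk and Smyth \cite{AFS16} asserts that $\M_g(\alpha)$ is the good moduli space of an open substack of $\cU_g$. They predicted the value of $\alpha$ at which a curve with $\GG_m$-action should appear by computing characters, and proved that these characters agree with intersection numbers on families of stable limits \cite[Theorem 5.2]{AFS16}. In deriving the predictions they assume that worse-than-nodal curves occur in codimension at least two, in order to make $K+\alpha\delta$ descend. The descent itself is part of the version of the principle in \cite[Question 1.1]{TV}; see also \cite[Section 6.3]{AHL}.

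The principle is known for $\alpha>2/3-\epsilon$ \cite{HH09,HH13,AFS17}, and for all $\alpha$ when $g\le4$ \cite{Has,HL,ADLW}. Beyond this, Chen and Yu \cite{CY} classified the smoothable Gorenstein singularities with $\GG_m$-action whose $\alpha$-value is at least $3/8$. Tasin and Viviani \cite{TV} showed that an intrinsic stability condition allows only the predicted singularities for $\alpha\ge5/9$, and Gori, Modin and Pernice \cite{GMP} found obstructions to the existence of good moduli spaces for curves with $A_r$ singularities. We show that in large genus the program cannot be completed inside $\cU_g$.

\begin{mainthm}
There is an integer $g_0$ with the following property. Let $g\ge g_0$ and $\alpha\in[0,3/8]\cap\QQ$. Then there is no locally closed substack $\cX\subset\cU_g$ with a good moduli space $\phi\colon\cX\to\M_g(\alpha)$ which extends the natural map on a dense open substack of $\cM_g$ and satisfies at least one of the following conditions:
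\begin{enumerate}
\item[(a)] the natural identification of $\phi^*\cO(1)$ with $K+\alpha\delta$ extends to an isomorphism of $\QQ$-line bundles on $\cX$;
\item[(b)] worse-than-nodal curves have codimension at least two in the closure of $\cX\cap\cM_g$ in $\cX$.
\end{enumerate}
\end{mainthm}

In particular, \cite[Question 1.1]{TV} has a negative answer in this range. The reason is that character theory and intersection theory stop agreeing at $\alpha=3/8$. Consider a plane quartic $T$ attached at three points to a general curve $D$, and a smoothing of $T\cup D$ with regular total space. Moving $T$ in a pencil forces the sections of $K+\alpha\delta$ to vanish at $T\cup D$ to a definite order when $\alpha<3/8$. A curve replacing $T\cup D$ must have characters which account for this vanishing. The obvious candidate, obtained by contracting $T$, is not Gorenstein. We prove that every Gorenstein limit falls short (Theorem \ref{T:characters}). The endpoint $\alpha=3/8$ then follows by a variation of GIT.

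The difficulty is that nothing is known in advance about the limit. It may be non-reduced, it may not contain $D$, and its canonical system may have fixed components. We use duality only at general points of its components, where it says that certain sums of residues are integral. Together with Voisin's theorem on generic syzygies, this also shows that every Gorenstein degeneration of a very general smooth curve satisfies $\chi_\kappa\ge(6-o(1))\chi_\lambda$.

Several ingredients have antecedents. Wang and Xu \cite{WX} ruled out a compactification by comparing the degrees of a line bundle on different fillings of one family. Syzygies were used to compute divisor classes and bound slopes by Hirschowitz and Ramanan \cite{HR} and by Konno \cite{Kon}. The cubic form of Section \ref{S:general} is a substitute for the apolar cubic of a canonical curve \cite{IR}, and we estimate it by a Koszul flattening in the sense of Landsberg and Ottaviani \cite{LO}.

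We have not computed $g_0$; the argument would give a very large value. We do not treat non-Gorenstein curves, or stacks satisfying neither (a) nor (b).

\subsection{Notation}
The ground field $k$ is algebraically closed of characteristic $0$. We may and do assume that it is uncountable, and we enlarge it when needed. Curves in $\cU_g$ may be non-reduced, so we define
\[
\lambda=\det R\pi_*\omega,\qquad \kappa=\det R\pi_*\omega^2-\lambda,\qquad \delta=12\lambda-\kappa,\qquad K=13\lambda-2\delta ,
\]
where $\pi$ is the universal curve. Then
\[
K+\alpha\delta=(2-\alpha)L_\beta,\qquad\text{where } L_\beta:=\kappa-\beta\lambda\ \text{ and }\ \beta=\frac{11-12\alpha}{2-\alpha}.
\]
The interval $0\le\alpha\le3/8$ corresponds to $11/2\ge\beta\ge4$. We assume $g\ge24$. Then $K+\alpha\delta$ is big \cite{HM,EH} with finitely generated section ring \cite{BCHM}, so $\M_g(\alpha)$ is a normal projective variety birational to $\M_g$. All constants implied by $O(\cdot)$ are absolute.

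We use the following facts from \cite[Lemma 4.14, Theorem 4.16]{Alp}. A good moduli space morphism from a stack of finite type is surjective and universally closed, separates disjoint closed substacks, preserves coherence, and has target of finite type. A stack affine over its source has a good moduli space, namely the relative spectrum of the direct image of its structure sheaf.

\section{Characters of Gorenstein models}\label{S:models}

Let $S\to\Spec k[[t]]$ be a stable curve of genus $g$ with smooth generic fiber. Put $R=k[[s]]$ with $s^n=t$. Let $F$ be the fraction field of $R$, and let $\nu$ be its valuation, with $\nu(s)=1$.

\begin{definition}
A \emph{Gorenstein model of $S$ of order $n$} is a family $S'\in\cU_g(R)$ together with an isomorphism between the generic fibers of $S'$ and $S_R$. If $\cL$ is a line bundle on $\cU_g$, the \emph{character} $\chi_\cL=\chi_\cL(S'/S)$ is the integer defined by the equality of lattices
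\[
\cL|_{S'}=s^{-\chi_\cL}\,\cL|_{S_R}.
\]
\end{definition}

If $S$ is constant and $S'$ is a $\GG_m$-equivariant degeneration, this is, up to sign, the character of the special fiber as defined in \cite{AFS16}.

\begin{definition}
A \emph{$\beta$-compactification} is an integral algebraic stack $\cX$ of finite type, with a projective good moduli space and a morphism $\cX\to\cU_g$, such that:
\begin{enumerate}
\item over $\cM_g$ the morphism is a non-empty open immersion;
\item some positive multiple $mL_\beta$ is generated on $\cX$ by sections which are regular on $\Mg g$.
\end{enumerate}
\end{definition}

\begin{lem}\label{L:reduction}
Suppose that $\cX\to\M_g(\alpha)$ is as in the Main Theorem and satisfies \emph{(a)} or \emph{(b)}. Then there is a $\beta$-compactification with good moduli space $\M_g(\alpha)$ on which a multiple of $L_\beta$ is the pullback of an ample line bundle.
\end{lem}

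\begin{proof}
Write $X=\M_g(\alpha)$, and replace $\cX$ by the normalization of the closure of $\cX\cap\cM_g$. Its good moduli space is finite and birational over $X$, and so equals $X$. In case (a) this finishes the proof.

In case (b), the sections of $mL_\beta$ on $\Mg g$ extend to $\cX$ by normality. For $m$ sufficiently divisible they are the sections of a very ample line bundle $A$ on $X$. We obtain a non-zero map $\phi^*A\to mL_\beta$. Let $\cX'$ be the complement of its zero divisor. Since $\cX'\to\cX$ is affine, it suffices to show that $\phi_*\cO_{\cX'}=\cO_X$.

Let $\Delta\subset X$ be a prime divisor. It is generically Cartier, so it is dominated by a prime divisor $\Delta'\subset\cX$. By (b), the generic point of $\Delta'$ lies in $\Mg g$. The fixed divisors of $|mL_\beta|$ are contracted by $\M_g\dashrightarrow X$, so $\Delta'$ is not fixed, and it meets $\cX'$. Hence a local section of $\phi_*\cO_{\cX'}$, viewed as a rational function on $X$, has no pole along $\Delta$. As $X$ is normal, the section is regular.
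\end{proof}

\begin{prop}\label{P:order}
Let $\cX$ be a $\beta$-compactification containing the generic fiber of $S$. Then $S$ has a Gorenstein model in $\cX$. For every such model there are $m>0$ and a non-zero section $\sigma\in\HH^0(\Mg g,mL_\beta)$ such that
\[
\beta\chi_\lambda-\chi_\kappa=\frac nm\,\ord_t(\sigma|_S)\ge0 .
\]
\end{prop}

\begin{proof}
A model exists because $\cX$ is universally closed. Choose $\sigma$ regular on both $\cX$ and $\Mg g$ and non-zero at the special point of the model. It generates $mL_\beta|_{S'}$, which gives the formula.
\end{proof}

\section{Character estimates}\label{S:estimates}

\subsection{Computing characters on a semistable model}
Fix $S$ and a Gorenstein model $S'$. After a finite base change there is a regular surface $Z$ over $R$, with reduced simple normal crossing special fiber $Z_0$, and with morphisms
\[
S_R\xleftarrow{\ f\ }Z\xrightarrow{\ f'\ }S'
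\]
that are the given identifications on the generic fiber. We identify an integer-valued function on the components of $Z_0$ with a vertical divisor. Define functions $u$ and $a$ by
\[
\omega:=f^*\omega_{S_R},\qquad \omega':=f'^*\omega_{S'}=\omega(u),\qquad \omega_Z=\omega(a),
\]
where all dualizing sheaves are relative. We have $a\ge0$ because $S_R$ has canonical singularities. If $z$ is a section of $Z$, we write $u(z)$ for the value of $u$ on the component that $z$ meets, and likewise for other functions. The trace map $f'_*\omega_Z\to\omega_{S'}$ gives an inclusion
\[
E_0:=\HH^0(S_R,\omega_{S_R})=\HH^0(Z,\omega_Z)\ \subset\ E:=\HH^0(S',\omega_{S'}).
\]
An element of $E$, viewed as a rational section of $\omega$, has order at least $-u(Y)$ along each component $Y$.

\begin{lem}\label{L:basic}
We have $u\ge0$, and $u(Y)\ge a(Y)$ if $f'$ does not contract $Y$. Moreover,
\[
\chi_\kappa=u\cdot(\omega+\omega')\ge0,\qquad \chi_\lambda\le\len(E/E_0).
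\]
\end{lem}

\begin{proof}
The map $f'$ is finite over the generic points of the special fiber. The trace map therefore gives $u(Y)\ge a(Y)$ for non-contracted $Y$. If $Y$ is contracted, then $u\cdot Y=-\omega\cdot Y\le0$. Now $u\cdot Y=\sum(u(Y')-u(Y))$, the sum running over the edges $YY'$ of the dual graph. So if $u$ attains its minimum at a contracted component, it does so at every neighbor. Hence the minimum is attained at a non-contracted component, and $u\ge0$.

By duality, $\kappa$ is the second difference of $j\mapsto\det R\pi_*\omega^j$. The cone of $\cO_{S'}\to Rf'_*\cO_Z$ is supported on the special fiber. The Euler characteristic of its twist by $\omega_{S'}^j$ is thus linear in $j$, and does not contribute to $\kappa$. The same holds for $f$. So $\chi_\kappa$ may be computed on $Z$, where Riemann--Roch gives $u\cdot(2\omega+u)$. This is non-negative because $\omega$ and $\omega'$ are nef.

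Finally, the trace identifies $\HH^1(S',\omega_{S'})$ modulo torsion with $R$. Therefore $\chi_\lambda$ is $\len(E/E_0)$ minus the length of that torsion.
\end{proof}

\begin{lem}\label{L:residue}
There is a sum $P$ of disjoint sections of $Z$ with $P\cdot Y=\omega'\cdot Y$ for all $Y$, and for each $z\in P$ there are a generator $\theta_z$ of $\omega'|_z$ and an element $\rho_z\in F$ with $\nu(\rho_z)=a(z)-u(z)$, such that
\begin{equation}\label{E:residue}
\sum_{z\in P}\rho_z\,\frac{\eta_1(z)}{\theta_z}\cdots\frac{\eta_m(z)}{\theta_z}\in R\qquad\text{for all $m$ and all }\eta_1,\dots,\eta_m\in E.
\end{equation}
If $f'(Y)$ is a point or a rational curve, then $\cO(P)|_Y\simeq\omega'|_Y$. If $Y$ maps birationally onto a curve that no other component dominates, then $u(Y)=a(Y)$.
\end{lem}

\begin{proof}
On each reduced irreducible component $\Gamma$ of the special fiber of $S'$, choose $\deg(\omega_{S'}|_\Gamma)$ general points. At each chosen point $y$, take a local generator $\theta$ of $\omega_{S'}$ and a function $x$ restricting to a local parameter on $\Gamma$. The equation $x=0$ defines one section of $Z$ through each point of $f'^{-1}(y)$. Let $P$ be the sum of all these sections, and set $\theta_z=\theta(z)$ and $\rho_z=\Res_z(\theta/x)$. Since $\theta$ generates $\omega_Z(u-a)$ near $z$, the valuation of $\rho_z$ is as stated. The assertions about $P\cdot Y$ and $\cO(P)|_Y$ follow from the construction.

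The algebra $\widehat\cO_{S',y}/(x)$ is finite and flat over $R$. By adjunction, $\theta/x$ defines an $R$-linear map from this algebra to $R$, which over $F$ is the sum of residues. Thus $\sum\rho_z\xi(z)\in R$ for every $\xi\in\cO_{S',y}$, the sum running over the sections above $y$. Taking $\xi=\prod\eta_i/\theta^m$ and summing over $y$ proves \eqref{E:residue}. If there is only one section $z$ above $y$, then $\xi=1$ gives $u(z)\le a(z)$. With Lemma \ref{L:basic}, this proves the last assertion.
\end{proof}

\subsection{Two families}\label{S:families}
For the rest of this section, $S$ is a family of one of the following types.
\begin{enumerate}
\item[(I)] The special fiber is a very general smooth curve $D$ of genus $h=g$.
\item[(II)] The surface $S$ is regular. Its special fiber $T\cup D$ is obtained from very general pointed curves $(T,p_1,p_2,p_3)$ of genus $3$ and $(D,q_1,q_2,q_3)$ of genus $h=g-5$ by gluing $p_i$ to $q_i$.
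\end{enumerate}
Write $p=\sum p_i$ and $q=\sum q_i$. Generality is used as follows. The Jacobians of $D$ and $T$ are simple, and $D$ satisfies Voisin's theorem, recalled below. The curve $T$ is a plane quartic, and the $p_i$ are not collinear. The tangent line at each $p_i$ meets $T$ again in two distinct points outside $p$.

\begin{thm}\label{T:characters}
Let $S'$ be any Gorenstein model of $S$ of order $n$.
\begin{enumerate}
\item In type \emph{(I)}, $\ 6\chi_\lambda\le\bigl(1+O(\sqrt{(\log g)/g}\,)\bigr)\chi_\kappa$.
\item In type \emph{(II)}, if $g$ exceeds an absolute constant and $4<\beta\le11/2$, then
\[
\beta\chi_\lambda-\chi_\kappa<3(\beta-4)n .
\]
\end{enumerate}
\end{thm}

The constant $6$ in (1) is optimal: the degeneration to the cone over a canonical divisor has $\chi_\lambda=g+1$ and $\chi_\kappa=6g-6$.

We set up the proof in type (II). In type (I), omit everything involving $T$, and set the divisor $q$ and the function $d$ below equal to zero.

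The surface $Z$ is obtained from the minimal resolution of $S_R$ by repeatedly blowing up smooth points of the special fiber. Its dual graph consists of a \emph{skeleton}, made of three paths of length $n$ from $T$ to $D$, with trees attached. The function $a$ is the distance to the skeleton. Let $d$ and $e=n-d$ be the pullbacks to $Z$ of the divisors $T$ and $D$ of $S$. They are constant on the trees, and along each path they measure the distance from $D$ and from $T$, respectively. Put
\[
c=u(D),\qquad b=u(T).
\]

A further base change subdivides the edges, and multiplies $n$, $u$, $a$, the characters and all lengths of lattice quotients by its degree. The inequalities we prove are homogeneous. Given a rational number $\eps$, rescaled with the rest, we may therefore assume that $\eps$ is an integer and that no edge has $u>\eps$ at one end and $u<\eps$ at the other. We then say that $Z$ is \emph{adapted to $\eps$}.

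\begin{lem}\label{L:graph}
\hfill
\begin{enumerate}
\item Along an edge of a tree, directed away from the skeleton, $u$ drops by the number of sections of $P$ beyond that edge. If the drop is positive, then $a\le u$ at the far end.
\item The function $u$ is convex on each of the three paths.
\item For $\eps\ge c$, the set $U_\eps=\{u>\eps\}$ is either empty, or connected and contains $T$. In the second case, the number of sections of $P$ meeting $U_\eps$ plus the sum of the drops along the edges leaving $U_\eps$ equals $7$.
\item If $Y\in\{D,T\}$ and $u(Y)>0$, then $\cO(P)|_Y\simeq\omega(u)|_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $u\cdot Y=P\cdot Y-\omega\cdot Y$. Here $\omega\cdot T=7$, and $\omega\cdot Y=0$ for $Y\ne D,T$. Sum this identity over the components beyond an edge, over an interior vertex of a path together with its trees, and over a connected component of $U_\eps$. This gives the first assertion of (1), and then (2) and (3). If $z\in P$ lies on or beyond a vertex $Y$ of a tree, then $a(Y)\le a(z)\le u(z)\le u(Y)$. This completes (1).

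For (4), suppose that $f'(Y)$ is a curve of positive geometric genus. The Jacobians of $D$ and $T$ are simple of different dimensions, and all other components are rational. Hence $Y$ maps birationally and no other component dominates its image. Lemma \ref{L:residue} then gives $u(Y)=0$, a contradiction. So $f'(Y)$ is a point or a rational curve, and the same lemma applies.
\end{proof}

Next we divide $E$ between the two components. Put $N=\omega_S(-T)$, so that $N|_D=\omega_D$ and $N|_T=\omega_T(2p)$. Extend a basis of $\HH^0(D,\omega_D)$ by zero on $T$ and lift it to $\HH^0(S,\omega_S)$. The lifts are sections of $N$ and generate it along $D$. Changing a lift by an element of $t\HH^0(S,\omega_S)$ changes its restriction to $T$ by an arbitrary element of the base point free system $\HH^0(T,\omega_T(p))$. So we may choose the lifts to generate $N$ everywhere. Let $V\subset E_0$ be their $R$-span, a direct summand of rank $h$. Choose a basis $v_1,\dots,v_h$ of $V$ such that the $s^{-w_l}v_l$ form a basis of $E\cap V_F$. No $v_l$ vanishes along $D$, so
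\[
0\le w_l\le c,\qquad \lambda_D:=\sum w_l\le hc .
\]

Since the $p_i$ are not collinear, $\omega_S(jT)|_T=\omega_T((1-j)p)$ has no sections for $j\ge2$. Hence $\HH^0(S,\omega_S(T))$ consists of all forms on the generic fiber that are regular along $D$. Its reduction modulo $t$ injects into the rational forms on $D$, so the same description holds for $E^+=\HH^0(S,\omega_S(T))\otimes R$. In particular, $s^cE\subset E^+$. Every form on $T$ lifts to $\HH^0(S,\omega_S(-D))=t\HH^0(S,\omega_S(T))$, and so
\[
E^+/E_0\simeq\HH^0(T,\omega_T)\otimes R/(s^n).
\]
By the theory of elementary divisors, there are $\eta_1,\eta_2,\eta_3\in\HH^0(S,\omega_S(-D))\otimes R$, restricting to a basis of $\HH^0(T,\omega_T)$, and integers $0\le m_1\le m_2\le m_3\le n$, with
\[
E\cap E^+=E_0+\sum Rs^{-m_j}\eta_j,\qquad \lambda_T:=m_1+m_2+m_3\le3n .
\]
No $\eta_j$ vanishes along $T$, so $m_3\le b$. The quotient of $E$ by $(E\cap V_F)+(E\cap E^+)$ is generated by $g-h=5$ elements and is killed by $s^c$. Finally, put
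\[
\kappa_D=2hc+\sum_{z\in P}\min\bigl(u(z),2c\bigr),\qquad \kappa_T=7b+\sum_{z\in P}\max\bigl(u(z)-2c,0\bigr).
\]
By Lemma \ref{L:basic}, in type (II) we have
\begin{equation}\label{E:split}
\chi_\lambda\le\lambda_D+\lambda_T+5c,\qquad \chi_\kappa=\kappa_D+\kappa_T+c .
\end{equation}
In type (I) we have $0\le u\le c$, $\chi_\lambda\le\lambda_D$ and $\chi_\kappa=\kappa_D-2c$. The next two subsections prove the following estimates.

\begin{prop}\label{P:general}
In both types, $6\lambda_D\le\kappa_D+O(c\sqrt{h\log h})$.
\end{prop}

\begin{prop}\label{P:quartic}
In type \emph{(II)}, $4\lambda_T\le\kappa_T+10c$. If $c=0$ and $\lambda_T=3n$, then $\kappa_T\ge 63n/5$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:characters}]
Part (1) follows from Proposition \ref{P:general} and $\kappa_D\ge2hc$. For (2), the same two facts and $\beta\le11/2$ give
\[
\beta\lambda_D-\kappa_D\le-hc/6+O(c\sqrt{h\log h}).
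\]
Combining this with \eqref{E:split} and Proposition \ref{P:quartic}, we find
\[
\beta\chi_\lambda-\chi_\kappa\le(\beta-4)\lambda_T-c
\]
once $h$ exceeds an absolute constant. This proves (2) unless $c=0$ and $\lambda_T=3n$. In that case $\chi_\lambda\le3n$ and $\chi_\kappa\ge63n/5>12n$, so (2) holds again.
\end{proof}

\subsection{The contribution of the general component}\label{S:general}

\begin{proof}[Proof of Proposition \ref{P:general}]
We may assume that $c>0$ and that $Z$ is adapted to $2c$. We also write $N$ for its pullback $\omega(-d)$ to $Z$. Let $Q\subset P$ be the sum of the sections with $u(z)\le2c$. By Lemma \ref{L:graph}(3), $|Q|=2h+O(1)$.

\smallskip\noindent
\emph{A cubic form.} Put $\gamma_z=\rho_z\theta_z^{-3}\in N^{-3}|_z\otimes F$. Since $\omega'=N(u+d)$, its valuation is $(2u+a+3d)(z)$. By \eqref{E:residue}, the form $\tau(v,v',v'')=\sum_z\gamma_zv(z)v'(z)v''(z)$ on $V$ satisfies
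\begin{equation}\label{E:cubic}
\nu\bigl(\tau(v_l,v_{l'},v_{l''})\bigr)\ge w_l+w_{l'}+w_{l''}.
\end{equation}
The right-hand side is at most $3c$. So \eqref{E:cubic} remains true if we discard the terms with $z\notin Q$, and replace every remaining $\gamma_z$ of valuation greater than $3c$ by an element of valuation $3c$. We do this.

The function $d_c=\min(d,c)$ satisfies $d_c\cdot D\le3$, and $d_c\cdot Y\le0$ for $Y\neq D$. As $u\ge0$, we get $P\cdot d_c=\omega\cdot d_c+u\cdot d_c\le7c+3c$. Hence
\begin{equation}\label{E:gamma}
\nu(\gamma_z)\ge0,\qquad \sum_{z\in Q}\nu(\gamma_z)\le Q\cdot(2u+a)+O(c).
\end{equation}

\smallskip\noindent
\emph{An auxiliary divisor.} Put $G=\max(2c-u,0)$ and $H=Q+G$, so that $0\le G\le2c$ and $G(D)=c$. If $Y\in U_{2c}$, then $H\cdot Y=0$. Otherwise $H\cdot Y$ is $\omega\cdot Y$ plus the sum of the drops along the edges from $U_{2c}$ to $Y$. Lemma \ref{L:graph} now gives
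\begin{equation}\label{E:H}
\cO(H)|_D\simeq\omega_D(q),\qquad H\cdot Y\ge0,\qquad \sum_{Y\ne D}H\cdot Y\le7,\qquad 0\le H\cdot a\le14c .
\end{equation}

\smallskip\noindent
\emph{Syzygy bundles.} Let $M$ be the kernel of the surjection $V\otimes\cO_Z\to N$. Put
\[
i=\lfloor h/2\rfloor,\qquad i'=h-1-i,\qquad r=\binom{h-1}{i}=\binom{h-1}{i'},\qquad \cE_j=\wedge^jM\otimes N^2 .
\]
Voisin's theorem \cite{V02,V05} states that $K_{j,1}(D,\omega_D)=0$ for $j\ge i$ when $D$ is general. Equivalently, $h^0(D,\wedge^jM\otimes\omega_D)=\binom h{j+1}$ for these $j$. This number is at most $2r$. The bundles $\wedge^iM\otimes\omega_D$ and $\wedge^{i'}M\otimes\omega_D$ on $D$ are Serre dual, and their Euler characteristics are $0$ or $\pm r$. Therefore
\begin{equation}\label{E:voisin}
h^0(D,\wedge^jM\otimes\omega_D)=O(r)\qquad\text{for all }j\ge i'.
\end{equation}

From now on $j\in\{i,i'\}$. We claim that
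\begin{equation}\label{E:cohomology}
h^0(Z_0,\cE_j(-H))+h^1(Z_0,\cE_j(-H))=O(r),\qquad h^0(Z_0,\cE_j)\le2hr+O(r).
\end{equation}
By \eqref{E:H}, after twisting by at most seven smooth points, $\cO(H)|_{Z_0}$ is the pullback of a line bundle on $T\cup D$ which has degree zero on $T$ and equals $\omega_D(q)$ on $D$. This twist and the normalization of the three nodes change dimensions by $O(r)$. So we may work on $T$ and $D$ separately. On $T$, the bundle $\wedge^jM$ has degree $O(r)$ and embeds in a trivial bundle of rank at most $2r$. Hence its twists by line bundles of bounded degree have $h^0+h^1=O(r)$. On $D$ the two bundles are $\wedge^jM\otimes\omega_D(-q)$ and $\wedge^jM\otimes\omega_D^2$. The first has Euler characteristic $O(r)$, and the second is a twist of $\wedge^jM\otimes\omega_D$ by $2h-2$ points. The claim follows from \eqref{E:voisin}.

Contraction with the evaluation map gives a surjection $\iota\colon\wedge^{j+1}V\otimes\cO_Z\to\wedge^jM\otimes N$ with kernel $\wedge^{j+1}M$. It induces the Koszul map
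\[
\partial\colon\wedge^{j+1}V\otimes V\longrightarrow\HH^0(Z,\cE_j).
\]
The source has rank $h\binom h{j+1}=2hr+O(r)$. After restriction to $D$ the kernel is $\HH^0(D,\wedge^{j+1}M\otimes\omega_D)$. By \eqref{E:voisin} and \eqref{E:cohomology}, the cokernel of $\partial$ is generated by $O(r)$ elements.

\smallskip\noindent
\emph{Restriction to $Q$.} Let $\Omega_j=\HH^0(Q,\cE_j)$, a free module of rank $r|Q|$. Let $W_j$ be the kernel of the composition
\[
\Omega_j\to\HH^1(Z,\cE_j(-Q))\to\HH^1(G,\cE_j(-Q)).
\]
We use the exact sequence
\[
0\to\cE_j(-H)\to\cE_j(-Q)\to\cE_j(-Q)|_G\to0 .
\]
By \eqref{E:cohomology}, $\HH^1(Z,\cE_j(-H))$ has $O(r)$ generators. The quotient of $W_j$ by the image of $\HH^0(Z,\cE_j)$ is a subquotient of this module. Thus the quotient of $W_j$ by the image of $\partial$ has $O(r)$ generators. Equivalently,
\begin{equation}\label{E:summand}
\text{the image of $\partial$ contains a direct summand of $W_j$ of corank }O(r).
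\end{equation}
The free module $\HH^0(Z,\cE_j(-Q))$ has the same rank as $\HH^0(Z,\cE_j(-H))$, which is $O(r)$. So $\HH^0(G,\cE_j(-Q))$ also has $O(r)$ generators. It is killed by $s^{2c}$, and hence has length $O(rc)$. Riemann--Roch on $G$ now gives
\begin{equation}\label{E:index}
\len(\Omega_j/W_j)\le\frac r2\,G\cdot(G+\omega_Z)+r\,G\cdot Q-G\cdot c_1(\cE_j)+O(rc).
\end{equation}

\smallskip\noindent
\emph{An upper bound for a minor.} The wedge product is a perfect pairing $\cE_i\times\cE_{i'}\to N^3$. In particular $c_1(\cE_i)+c_1(\cE_{i'})=3rN$. Multiplying by $\gamma_z$ and summing over $Q$ defines a pairing $\Omega_i\times\Omega_{i'}\to R$, whose determinant has valuation $r\sum\nu(\gamma_z)$. Let $\Delta$ be the determinant of its restriction to $W_i\times W_{i'}$. By \eqref{E:gamma} and \eqref{E:index},
\[
\nu(\Delta)/r\le Q\cdot(2u+a)+G\cdot H+G\cdot\omega_Z+G\cdot Q-3\,G\cdot N+O(c).
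\]
By \eqref{E:H}, the following equalities hold up to $O(c)$:
\[
G\cdot H=2hc,\quad G\cdot N=2hc,\quad G\cdot Q=4hc-Q\cdot u,
\]
\[
G\cdot\omega_Z=G\cdot\omega+(H-Q)\cdot a=2hc-Q\cdot a .
\]
Hence
\[
\nu(\Delta)/r\le2hc+Q\cdot u+O(c)\le\kappa_D+O(c).
\]

Let $\mathsf A$ be the matrix of the pairing on the images under $\partial$ of the monomials $v_I\otimes v_l$ and $v_J\otimes v_{l'}$, where $|I|=i+1$ and $|J|=i'+1$. Choose bases of $W_i$ and $W_{i'}$ extending bases of the summands in \eqref{E:summand}, and expand $\Delta$ along the $O(r)$ remaining rows and columns. All entries lie in $R$. So $\Delta$ is an $R$-linear combination of minors of some size $\ell=2hr+O(r)$ taken on those summands. By the Cauchy--Binet formula, it is also an $R$-linear combination of $\ell\times\ell$ minors of $\mathsf A$. One such minor $\Delta'$ therefore satisfies
\begin{equation}\label{E:upper}
\nu(\Delta')\le r\bigl(\kappa_D+O(c)\bigr).
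\end{equation}

\smallskip\noindent
\emph{A lower bound for every minor.} We have $\iota(v_I)\wedge\iota(v_J)=\pm\iota(\iota(v_I)\wedge v_J)$ and $|I|+|J|=h+1$. So an entry of $\mathsf A$ vanishes unless $I\cap J$ is a single index $l''$, and in that case it equals $\pm\tau(v_l,v_{l'},v_{l''})$. Write $w_I=\sum_{l\in I}w_l$, and put
\[
x_{I,l}=w_I+w_l-\frac{i+2}h\lambda_D,\qquad x'_{J,l'}=w_J+w_{l'}-\frac{i'+2}h\lambda_D .
\]
By \eqref{E:cubic}, every entry has valuation at least $x_{I,l}+x'_{J,l'}+3\lambda_D/h$.

The numbers $x_{I,l}$ sum to zero over all rows, and $\Delta'$ omits only $O(r)$ rows. Since $0\le w_l\le c$, Hoeffding's inequality \cite{Hoe} shows that at most $2^hh^{-4}\le2rh^{-3}$ subsets $I$ satisfy $w_I>\lambda_D/2+c\sqrt{2h\log h}$. The corresponding rows have $x_{I,l}\le(h+1)c$, so they contribute $O(rc)$ in total. Every other row has $x_{I,l}\le c\sqrt{2h\log h}+c$. Thus the sum of $x_{I,l}$ over the omitted rows is at most $O(rc\sqrt{h\log h})$. The same holds for the columns. It follows that
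\[
\nu(\Delta')\ge\frac{3\ell\lambda_D}h-O(rc\sqrt{h\log h})=r\bigl(6\lambda_D-O(c\sqrt{h\log h})\bigr).
\]
Comparison with \eqref{E:upper} proves the proposition.
\end{proof}

\subsection{The contribution of the quartic}

\begin{proof}[Proof of Proposition \ref{P:quartic}]
If $b\le2c$, then $\lambda_T\le3b$ gives $4\lambda_T\le7b+10c$, and the second assertion is vacuous. So let $2c<\eps<b$ with $\eps$ rational, and assume that $Z$ is adapted to $\eps$. We prove both assertions up to multiples of $\eps$, and let $\eps$ tend to $2c$ at the end.

\smallskip\noindent
\emph{Four sections.} By Lemma \ref{L:graph}, the set $U=U_\eps$ together with the edges leaving it is a tree rooted at $T$. Call the far ends of these edges \emph{exits}; on them $u=\eps$. The $i$-th path of the skeleton contains exactly one exit $Y_i$, at a distance $\ell_i<n$ from $T$.

At each exit choose as many new sections, through distinct smooth points of $Z_0$, as the drop of $u$ along the incoming edge, but choose one fewer at each $Y_i$. Add the sections of $P$ that meet $U$. By Lemma \ref{L:graph}(3), we obtain $7-3=4$ sections $z_1,\dots,z_4$. Put $\tilde u=u+e$. Along each edge of our tree, $\tilde u$ drops by the number of the $z_j$ beyond that edge.

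Let $\bar z_j\in T$ be the specialization of $z_j$ in $S_R$. Lemma \ref{L:graph}(4) and $\omega|_T=\omega_T(p)$ show that $\sum\bar z_j$ is a canonical divisor. It is therefore cut out on $T$ by a line $\Lambda$.

Let $\langle j,l\rangle$ be the number of edges shared by the paths from $T$ to $z_j$ and to $z_l$ in our tree. Adding up the drops of $\tilde u$, we find
\begin{equation}\label{E:potential}
\tilde u(z_j)=b-\sum_{l=1}^4\langle j,l\rangle,\qquad \langle j,j\rangle=a(z_j)+e(z_j),\qquad \eps+\ell_i=b-\sum_{\bar z_j=p_i}e(z_j).
\end{equation}
If $\eta_j|_T\in\HH^0(T,\omega_T)$ does not vanish at $p_i$, then $\eta_j$ has order $\ell_i$ along $Y_i$ as a section of $\omega$. Since $s^{-m_j}\eta_j\in E$, this forces $\ell_i\ge m_j-\eps$. The matrix $(\eta_j(p_i))$ is invertible, so
\begin{equation}\label{E:necks}
\ell_i\ge m_1-\eps,\qquad \ell_1+\ell_2+\ell_3\ge\lambda_T-3\eps .
\end{equation}
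Put $\Sigma=\sum_j\tilde u(z_j)\le4b$. From \eqref{E:potential} and \eqref{E:necks} we get
\begin{equation}\label{E:kappaT}
\kappa_T\ \ge\ 7b+\sum_ju(z_j)-4\eps\ \ge\ 4b+\Sigma+\lambda_T-4\eps .
\end{equation}

\smallskip\noindent
\emph{An exceptional case.} Suppose that, after renumbering, $\bar z_1=\bar z_2=p_i$ and $e(z_1)+e(z_2)\ge n$. Then $\ell_i\ge n/2$, and \eqref{E:potential} and \eqref{E:necks} give $b\ge n+\max(n/2,m_1)$. The line $\Lambda$ is tangent at $p_i$, so $\bar z_3$ and $\bar z_4$ are distinct and lie outside $p$. For $j=3,4$ we then have $u(z_j)=b-a(z_j)$. Since $a(z_j)\le u(z_j)$ by Lemma \ref{L:graph}(1), we get $u(z_j)\ge b/2$. Thus $\kappa_T\ge8b-4\eps$. This is at least $12n-4\eps\ge4\lambda_T-4\eps$, and it is at least $16n-4\eps$ if $\lambda_T=3n$.

\smallskip\noindent
\emph{The remaining case.} Choose two of the forms $\eta_j$, say $\eta$ and $\eta'$, with exponents $m$ and $m'$, which give homogeneous coordinates on $\Lambda$. As sections of $\omega_S(-D)$ they define a morphism $\xi$ from a neighborhood of the $\bar z_j$ in $S_R$ to $\PP^1_R$. It embeds the scheme $T\cap\Lambda$ in $\PP^1$. We claim that, in local trivializations of $\omega_S(-D)$,
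\begin{equation}\label{E:minors}
\nu\bigl(\eta(z_j)\eta'(z_l)-\eta(z_l)\eta'(z_j)\bigr)=\langle j,l\rangle\qquad\text{for }j\ne l .
\end{equation}
If $\bar z_j\ne\bar z_l$, both sides are zero. Otherwise $\xi|_T$ is \'etale at the common point, and the left side is $\nu(\xi(z_j)-\xi(z_l))$ in an affine coordinate. If that point is not a node, this is the intersection number of the two sections in $S_R$, which is $\langle j,l\rangle$.

At a node, write $S_R$ as $xy=t$ with $T=\{y=0\}$. Then $\nu(x(z_j))=e(z_j)$ and $\nu(x(z_j)-x(z_l))=\langle j,l\rangle$. Since we are not in the exceptional case,
\[
\nu\bigl(y(z_j)-y(z_l)\bigr)=\langle j,l\rangle+n-e(z_j)-e(z_l)>\langle j,l\rangle .
\]
As $\xi$ is a power series in $x,y$ whose coefficient of $x$ is a unit, \eqref{E:minors} follows.

Let $\zeta_0,\dots,\zeta_3$ be the cubic monomials in the elements $s^{-m}\eta$ and $s^{-m'}\eta'$ of $E$. For each new section $z$, choose any generator $\theta_z$ of $\omega'|_z$ and any $\rho_z$ of valuation $a(z)-u(z)$. Consider the $4\times4$ matrix with entries
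\[
\sum_{j=1}^4\rho_{z_j}\,\frac{\zeta_l(z_j)\,\zeta_{l'}(z_j)}{\theta_{z_j}^6}.
\]
Each entry differs from a sum of the form \eqref{E:residue} only by terms at sections where $u\le\eps$, and such terms have valuation at least $-\eps$. So the determinant has valuation at least $-4\eps$. On the other hand, $\omega'$ is the pullback of $\omega_S(-D)$ twisted by $\tilde u$. By the Vandermonde formula, \eqref{E:minors} and \eqref{E:potential}, the valuation of the determinant equals
\[
\sum_j(a-u)(z_j)+2\sum_{j<l}\langle j,l\rangle+6\Sigma-12(m+m')=4\bigl(b+\Sigma-3(m+m')\bigr).
\]
We conclude that
\[
b+\Sigma\ge3(m_1+m_2)-\eps .
\]
Since $b\ge m_3$, inequality \eqref{E:kappaT} gives $\kappa_T\ge4\lambda_T-5\eps$. Moreover, $\Sigma\le4b$ implies $4b+\Sigma\ge\frac85(b+\Sigma)$. So if $\lambda_T=3n$, then $\kappa_T\ge\frac{48}5n+3n-6\eps$.

Letting $\eps$ tend to $2c$ in the two cases proves both assertions.
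\end{proof}

\section{Comparison with intersection theory}\label{S:intersection}

Take a general pencil of plane quartics and mark three of its base points. Attach a fixed three-pointed curve of genus $g-5$ along the resulting sections. This defines a rational curve $B\to\Mg g$.

The total space of the pencil is the blow-up of $\PP^2$ in $16$ points. Its Hodge bundle has degree $3$, its relative dualizing sheaf has self-intersection $9$, and each marked section has self-intersection $-1$. Hence
\[
\lambda\cdot B=3,\qquad \psi_i\cdot B=1,\qquad \kappa\cdot B=9+3=12,\qquad L_\beta\cdot B=-3(\beta-4).
\]
Thus $B$ has slope $8$, and $K+\alpha\delta$ is negative on $B$ exactly when $\alpha<3/8$.

\begin{lem}\label{L:vanishing}
If $S$ is of type \emph{(II)} and $\sigma\in\HH^0(\Mg g,mL_\beta)$ is non-zero, then
\[
\ord_t(\sigma|_S)\ge3m(\beta-4).
\]
\end{lem}

\begin{proof}
The gluing map $\Mg{3,3}\times\Mg{g-5,3}\to\Mg g$ is unramified, with smooth irreducible source. Its conormal bundle $\mathcal C$ is the direct sum, over the three nodes, of the tensor products of the cotangent lines of the two branches. Hence $\mathcal C|_B\simeq\cO(1)^{\oplus3}$.

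Let $\mu$ be the order of vanishing of $\sigma$ along this stratum. The leading term of $\sigma$ is a non-zero section of $mL_\beta\otimes\operatorname{Sym}^\mu\mathcal C$. The curves $B$ cover a dense subset of the stratum, so this section is non-zero on a general one. Therefore $\mu-3m(\beta-4)\ge0$. Since the special fiber of $S$ lies on the stratum, $\ord_t(\sigma|_S)\ge\mu$.
\end{proof}

\begin{thm}\label{T:none}
If $g$ exceeds an absolute constant, there is no $\beta$-compactification with $4<\beta\le11/2$.
\end{thm}

\begin{proof}
Suppose that $\cX$ is one. A general arc in the deformation space of $T\cup D$ which smooths each node to first order gives a family $S$ of type (II) with generic fiber in $\cX$. By Proposition \ref{P:order} and Lemma \ref{L:vanishing}, $S$ has a Gorenstein model with $\beta\chi_\lambda-\chi_\kappa\ge3(\beta-4)n$. This contradicts Theorem \ref{T:characters}(2).
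\end{proof}

Together with Lemma \ref{L:reduction}, this proves the Main Theorem for $0\le\alpha<3/8$.

\section{Variation of GIT at $\alpha=3/8$}

By Lemma \ref{L:reduction} and Theorem \ref{T:none}, the remaining case of the Main Theorem follows from the next statement.

\begin{prop}
Let $g$ be sufficiently large. Let $\cX$ be a $4$-compactification with good moduli space $\phi\colon\cX\to X$, on which a multiple of $L_4$ is the pullback of an ample line bundle. Then an open substack of $\cX$ is a $(4+\epsilon)$-compactification for all sufficiently small rational $\epsilon>0$.
\end{prop}

\begin{proof}
We first show that a very general smooth curve $D$ is a closed point of $\cX$. Any specialization of $[D]$ in $\cX$ is the special point of a Gorenstein model $S'$ of the constant family $S$. The induced map to $X$ is constant and $L_4$ descends, so $\chi_\kappa=4\chi_\lambda$. By Theorem \ref{T:characters}(1) and Lemma \ref{L:basic}, this forces $\chi_\kappa=0$. Hence $c=0$ and $u=0$. Then $E_0$ generates $\omega_{S'}$, and defines a finite birational morphism from $S'$ to the canonically embedded $S_R$. As $S_R$ is normal, this is an isomorphism. So the specialization is $[D]$ itself.

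Let $\cX_0\subset\cX$ be the open substack of smooth curves without automorphisms. The closed substacks $\{[D]\}$ and $\cX\smallsetminus\cX_0$ have disjoint closed images in $X$. Over a neighborhood of $\phi([D])$, the stack $\cX$ is therefore an algebraic space, and $\phi$ is an isomorphism.

The $\cO_X$-algebra $\mathcal A=\bigoplus_{j\ge0}\phi_*(\lambda^{-j})$ is finitely generated, because its spectrum is the good moduli space of a line bundle over $\cX$. Let $\cX^-\subset\cX$ be the locus where some local section of $\mathcal A$ of positive degree does not vanish. It is non-empty by the previous paragraph, and its good moduli space is $\Proj\mathcal A$. A multiple of $-\lambda$ descends to a line bundle on $\Proj\mathcal A$ which is ample over $X$. So for small $\epsilon>0$, a multiple $mL_{4+\epsilon}=m(L_4-\epsilon\lambda)$ is globally generated on $\cX^-$.

It remains to see that every $\sigma\in\HH^0(\cX^-,mL_{4+\epsilon})$ is regular on $\Mg g$. Let $S$ be any stable family with smooth generic fiber in $\cX^-$, and choose a Gorenstein model of $S$ in $\cX^-$. It is also a model in $\cX$. By Proposition \ref{P:order} and Lemma \ref{L:basic}, we have $4\chi_\lambda\ge\chi_\kappa\ge0$. Since $\sigma$ is regular on the model,
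\[
n\ord_t(\sigma|_S)\ \ge\ m\bigl((4+\epsilon)\chi_\lambda-\chi_\kappa\bigr)\ \ge\ 0 .
\]
Taking $S$ through a general point of an arbitrary prime divisor of $\Mg g$ shows that $\sigma$ has no poles.
\end{proof}

\end{document}
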